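\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}[section]
\numberwithin{equation}{section}

\newcommand{\Rd}{\mathbb{R}^d}
\newcommand{\Cd}{\mathbb{C}^d}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\cG}{\mathcal G}
\newcommand{\cF}{\mathcal F}
\newcommand{\cE}{\mathcal E}
\newcommand{\cL}{\mathcal L}
\newcommand{\cD}{\mathcal D}
\newcommand{\uxx}{u_{(\xi)(\xi)}}
\newcommand{\wt}{|\xi|^2+\frac{\psi_{(\xi)}^2}{\psi}}

\begin{document}

\title[Regularity of degenerate Monge-Amp\`ere equations]{Interior regularity of degenerate real and complex Monge-Amp\`ere equations beyond the exponent $1/d$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
For the real equation $\det(u_{x^ix^j})=f\ge0$ in a uniformly convex domain $D\subset\Rd$, we prove that the solution of the Dirichlet problem belongs to $C^{1,1}_{loc}(D)\cap C^{0,1}(\bar D)$ whenever $\partial D$, the boundary values and $f^{1/(d-1)}$ are of class $C^{1,1}$. The H\"older exponents of the boundary and the boundary values, the power $1/(d-1)$, and the growth rate in our second derivative estimate are all optimal.

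For the complex equation $\det(u_{z^j\bar z^k})=f\ge0$ in a strictly pseudoconvex $C^{2,\alpha}$ domain in $\Cd$ with $C^{1,1}$ boundary values, we prove the same regularity if $f^{1/p}\in C^{1,1}(\bar D)$ for some $p>d-1$. At the critical value $p=d-1$ we prove that the complex Hessian is locally bounded.
\end{abstract}

\maketitle

\section{Introduction}

We begin with the Dirichlet problem
\begin{equation}\label{RMA}\tag{Real M-A}
\left\{\begin{array}{rcll}
\det(u_{x^ix^j})&=&f&\text{in }D\\
u&=&g&\text{on }\partial D,
\end{array}\right.
\end{equation}
where $D\subset\Rd$, $d\ge2$, is bounded and uniformly convex, $f\ge0$, and $u$ is the convex Aleksandrov solution. When $f$ may vanish, $C^{1,1}$ is the highest regularity to be expected. The following results give conditions under which it is attained.
\begin{itemize}
\item Trudinger and Urbas \cite{TU} obtained $u\in C^{1,1}_{loc}(D)$ for $f=0$, with $\partial D$ and $g$ of class $C^{1,1}$.
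\item For $\partial D$ and $g$ of class $C^{3,1}$, Krylov \cite{Kr} obtained $u\in C^{1,1}(\bar D)$ if $f^{1/d}\in C^{1,1}(\bar D)$. Guan, Trudinger and Wang \cite{GTW} reached the exponent $1/(d-1)$, which is optimal by an example of Wang \cite{Wa}.
\item B\l ocki \cite{B1} obtained $u\in C^{1,1}_{loc}(D)$ for $\partial D$, $g$ and $f^{1/(d-1)}$ of class $C^{1,1}$, provided that $g=0$ or that $f>0$ near $\partial D$.
\item Zhou \cite{Z1} (see also \cite{Z2}) obtained $u\in C^{1,1}_{loc}(D)$ for $g\in C^{1,1}$ without these provisos, assuming that $\partial D\in C^3$ and that $f^{1/d}$ is Lipschitz and semiconvex.
\end{itemize}
The recent Pogorelov type estimates for degenerate equations (see \cite{L1} and its references) apply only where $u$ lies strictly below a regular convex function with the same boundary values. Our first result removes the provisos from B\l ocki's theorem.
\begin{itemize}
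\item If $\partial D$, $g$ and $f^{1/(d-1)}$ are of class $C^{1,1}$, then $u\in C^{1,1}_{loc}(D)\cap C^{0,1}(\bar D)$ and
$$0\le\uxx\le N\bigg(\wt\bigg),$$
where $\psi$ is a defining function of $D$.
\end{itemize}
The estimate has the form found in \cite{Z1}, where its sharpness was left open. We show that it is sharp.

We turn to the problem
\begin{equation}\label{CMA}\tag{Complex M-A}
\left\{\begin{array}{rcll}
\det(u_{z^j\bar z^k})&=&f&\text{in }D\\
u&=&g&\text{on }\partial D,
\end{array}\right.
\end{equation}
where $D\subset\Cd$, $d\ge2$, is bounded and strictly pseudoconvex, and $u$ is the plurisubharmonic solution of Bedford and Taylor.
\begin{itemize}
\item Under the assumption $f^{1/d}\in C^{1,1}(\bar D)$, interior $C^{1,1}$ regularity is due to Bedford and Taylor \cite{BT} in the ball and to Zhou \cite{Z1} in $C^3$ domains. Global regularity for $C^{3,1}$ data is due to Krylov \cite{Kr}.
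\item Under the assumption $f^{1/(d-1)}\in C^{1,1}$, the Laplacian was bounded by B\l ocki \cite{B2} on compact K\"ahler manifolds (see \cite{L2} for recent variants) and by Pli\'s \cite{P2} in a special case. These results do not bound the real Hessian. Pli\'s \cite{P1} also showed that the exponent cannot be raised.
\end{itemize}
For $\partial D\in C^{2,\alpha}$ and $g\in C^{1,1}$ we prove the following.
\begin{itemize}
\item If $f^{1/p}\in C^{1,1}(\bar D)$ for some $p>d-1$, then $u\in C^{1,1}_{loc}(D)\cap C^{0,1}(\bar D)$. The same holds if $f^{1/(d-1)}$ is nonnegative and $C^{2,\alpha}$ near $\bar D$. In $\mathbb C^2$ this covers every smooth nonnegative $f$ defined near $\bar D$.
\item If $f^{1/(d-1)}\in C^{1,1}(\bar D)$, then $u_{z\bar z}$ is locally bounded.
\end{itemize}
Thus $d-1$ is the threshold for $p$ in the complex case too. We do not know whether the real Hessian is locally bounded when $p=d-1$, or whether a $C^2$ boundary would suffice.

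Our proofs use the maximum principle. The weight above, and the device of letting $\xi$ move with the point, come from Krylov's quasiderivatives as used in \cite{Z1}. The way in which the exponent $1/(d-1)$ enters is that of \cite{Gu,B1,B2}. The complex Hessian is estimated by Yau's computation \cite{Ya}, with a multiple of the Cheng--Yau model metric \cite{CY} as reference. For the real Hessian we use second differences, as in \cite{BT}, a gradient term in the manner of Pogorelov, and the strict concavity that underlies the Evans--Krylov theorem (cf.\ \cite{CS}). The main new steps are an induction on the rank of the Hessian in Section 2, which treats the real equation, and a doubling of the step of the second difference in Section 3, which treats the complex one.

Besides the existence and comparison theorems for weak solutions, we use one published result: if $D$ is smooth and uniformly convex (strictly pseudoconvex), $f,g\in C^\infty(\bar D)$ and $f>0$ on $\bar D$, then $u\in C^\infty(\bar D)$ \cite{CNS,CKNS}.

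We write $u_{(\xi)}$ and $\uxx$ for real directional derivatives, and
$$\delta^2_\xi u(x)=u(x+\xi)+u(x-\xi)-2u(x).$$
Repeated indices are summed. Positive constants $N,c$ depend only on the data and on parameters already fixed, and $a\approx b$ means $cb\le a\le Nb$. We fix an even mollifier $\Theta$ with small support and put
$$v^\sharp(x)=\int v\big(x+\sqrt{\psi(x)}\,y\big)\Theta(y)\,dy.$$

\section{Interior $C^{1,1}$ regularity of the degenerate real Monge-Amp\`ere equation}

\subsection{Statement of the theorem}
Let $D=\{\psi>0\}\subset\Rd$, where
$$\max\psi=1,\qquad -K_0I\le\psi_{xx}\le-K_0^{-1}I\quad\text{a.e. in }\Rd.$$
Every bounded uniformly convex $C^{1,1}$ domain has this form: subtract from $1$ the square of its Minkowski gauge about an interior point.

\begin{theorem}\label{real}
Let $g\in C^{1,1}(\bar D)$, $f\ge0$, and $f^{1/p}\in C^{1,1}(\bar D)$ for some $p\ge d-1$. Then the convex solution of \eqref{RMA} belongs to $C^{1,1}_{loc}(D)\cap C^{0,1}(\bar D)$, and a.e. in $D$
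\begin{equation}\label{est}
0\le\uxx\le N\bigg(\wt\bigg),\quad\forall\xi\in\Rd,
\end{equation}
where $N=N(d,p,K_0,|g|_{1,1,D},|f^{1/p}|_{1,1,D})$.
\end{theorem}

\begin{remark}
No $p<d-1$ is admissible \cite{Wa}. The class $C^{1,1}$ cannot be replaced by $C^{1,\alpha}$, $\alpha<1$, for $g$ or for $\partial D$. Indeed, $u=|x'|^{1+\alpha}-1$, where $x=(x',x^d)$, solves the equation with $f=0$. It has $C^{1,\alpha}$ boundary values on the ball, and the smooth boundary values $-(x^d)^2$ on the uniformly convex $C^{1,\alpha}$ domain $\{|x'|^{1+\alpha}+(x^d)^2<1\}$.
\end{remark}

\begin{remark}\label{sharp}
The factor $1/\psi$ in \eqref{est} cannot be replaced by $o(1/\psi)$. In the unit ball let $f=0$ and $u=\varphi(x^d)$, where $\varphi''(s)=1/(1-s)$ if $1\le4^j(1-s)\le1+2^{-j}$ for some $j\ge1$, and $\varphi''=0$ otherwise. Then $\varphi'$ and $(1-s^2)\varphi''$ are bounded, so the boundary values are $C^{1,1}$. But $\psi u_{x^dx^d}\ge c$ on open sets accumulating at the north pole. This answers the question in \cite[Remark 2.2]{Z1}.
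\end{remark}

\subsection{Proof of Theorem \ref{real}}
Since $\psi$ has no third derivatives, a weight built from $\psi_x$ produces errors of critical size. However, if the Hessian has rank $l$, the maximum of $\psi$ along its kernel is a weight that produces none. We show by descending induction on $l$ that the deviation from rank $l$ can be neglected.

\medskip\noindent\emph{Step 1. Reduction.}
Put $k=f^{1/p}$. Mollify $\psi,g,k$ at a scale much smaller than $\varepsilon$, then subtract $\varepsilon$ from $\psi$ and add $\varepsilon$ to $k$. The new solutions are smooth up to the boundary. All solutions satisfy $|u-g|\le N\psi$, because $g-N\psi$ is a subsolution and $g+N\psi$ is concave. So they are uniformly Lipschitz, and by comparison they converge to $u$ as $\varepsilon\to0$. It therefore suffices to prove \eqref{est} for smooth data with $f>0$ and $1/2\le\max\psi\le1$.

Writing $u-g=\psi v$ with $v$ smooth and $|v|\le N$, we get
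\begin{equation}\label{bdry}
\uxx\le N|\xi|^2+N_u\sqrt\psi\,\big(|\xi|^2+\psi_{(\xi)}^2/\psi\big),
\end{equation}
where $N_u$ depends on $u$. Since $k\ge0$ on the ball of radius $c\psi(x)$ about $x$, Taylor's formula gives $|k_x|^2\le Nk/\psi$. Hence
\begin{equation}\label{logf}
|(\log f)_x|^2+|(\log f)_{xx}|\le\frac N{h\psi},\qquad h:=f^{1/(d-1)}.
\end{equation}
Let
$$n=(\psi_x)^\sharp,\qquad B(\xi)=|\xi|^2+(n\cdot\xi)^2/\psi,\qquad\|\xi\|^2=B(\xi)/\psi.$$
Then $|n-\psi_x|\le N\sqrt\psi$, so $B$ is comparable to the weight in \eqref{est} and $\psi+|n|^2\approx1$. The mollification of $\psi_x$ at scale $s$ has bounded first derivatives in $(x,s)$, and second derivatives $O(1/s)$. Therefore
\begin{equation}\label{nder}
|n_{(e)}|+|(\sqrt\psi)_{(e)}|\le N\sqrt\psi\|e\|,\qquad
|n_{(e)(e)}|+|(\sqrt\psi)_{(e)(e)}|\le N\sqrt\psi\|e\|^2.
\end{equation}

Suppose the theorem fails. Then $M=\sup\uxx/B(\xi)\to\infty$ along a sequence of smooth problems with uniformly bounded data. Put
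$$H=u_{xx}/M,\qquad L=H^{ij}\partial_i\partial_j,\qquad|\nabla v|^2=H^{ij}v_{x^i}v_{x^j},\qquad\rho=(\psi/M)^{1/d},$$
where $(H^{ij})=H^{-1}$. Let $\lambda_1\ge\dots\ge\lambda_d$ be the eigenvalues of $H$, and $\beta_1\ge\dots\ge\beta_d$ its eigenvalues relative to $B$. Then $\sup\beta_1=1$, $\lambda_2\le1$ and $\psi\lambda_1\le N$. Set
$$\cG=\psi^{-1}\sum\beta_i^{-1}\approx-L\psi/\psi+|\nabla\psi|^2/\psi^2.$$
Since $\prod\beta_i\approx M^{-d}f\psi$, the arithmetic-geometric mean inequality, applied to all $\beta_i^{-1}$ and to those with $i\ge2$, gives
\begin{equation}\label{amgm}
\frac1\psi\le N\rho\,\cG,\qquad\frac1{h\psi}\le\frac{N\rho}{\beta_1}\cG.
\end{equation}

For continuous $w$, we say that $Lw\ge a$ at $x$ if $w$ is touched from below at $x$ by a $C^2$ function satisfying this inequality. A sequence of nonnegative functions $\mathcal N$ is \emph{negligible} if there are continuous $w$ with $Lw\ge\mathcal N$ in $D$ and $\sup|w|\to0$. For $0<\gamma<d$ we have $-L\rho^\gamma\ge c\rho^\gamma\cG$. So $\rho^\gamma\cG$ is negligible for every $\gamma>0$.

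With $\sigma_l$ the elementary symmetric polynomial, let
$$X_l=\psi\,\sigma_l(\lambda),\qquad G_l=(\psi+|n|^2)\,\sigma_l(\beta).$$
We shall prove, for $l=d,\dots,1$:
\begin{equation}\tag{$P_l$}
\sup G_l\to0,\quad\text{and $X_l^\gamma\cG$ is negligible for every $\gamma>0$.}
\end{equation}
Since $(P_1)$ contradicts $\sup\beta_1=1$, this proves the theorem. Statement $(P_d)$ holds because $X_d=G_d\le N\rho^d$. From now on fix $l<d$, assume $(P_{l+1})$, and write $X=X_l$, $G=G_l$. As $X$ will be seen to be bounded, we may fix $\gamma\le1/8$. We always take $M$ large.

\medskip\noindent\emph{Step 2. Derivatives of $X$ and $G$.}
At a given point let $e_i$ be the eigenvectors of $H$, normalized by $H(e_i,e_i)=1$, and let $e^i$ be the dual basis. Then $\cG=\sum\|e_k\|^2$. Put
$$C_{ijk}=H_{(e_k)}(e_i,e_j),\quad C_k=(C_{ijk})_{i,j},\quad\Gamma_i=\sum_{j,k}C_{ijk}^2,\quad\cD=(\log f)_{xx}.$$
The tensor $C$ is symmetric. In the basis $e_i$ the equation gives
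$$\tr C_k=(\log f)_{(e_k)},\qquad LH=\sum C_k^2+\cD.$$
So $\log H$ has first derivatives $C_k$, and $L\log H=\cD$. Let a hat denote the action of a matrix on $l$-vectors as a derivation. For the exterior power $\mathbf H=\Lambda^lH$ we obtain
$$\mathbf H_{(e_k)}=\hat C_k,\qquad L\mathbf H=Q+\hat\cD,\qquad Q:=\sum\hat C_k^2,\qquad Q_{II}\le N\sum_{i\in I}\Gamma_i.$$
Here $I$ runs over the $l$-element subsets of $\{1,\dots,d\}$. We write $I_0=\{1,\dots,l\}$.

On $l$-covectors $\vartheta$ consider the quadratic forms
$$S^X(\vartheta)=\psi|\vartheta|^2,\qquad S^G(\vartheta)=\psi|\vartheta|^2+|n\wedge\vartheta|^2=(\psi+|n|^2)|\vartheta|^2_{B^{-1}}.$$
Then $X=\tr(S^X\mathbf H)$ and $G=\tr(S^G\mathbf H)$. Since $|e^i|^2_{B^{-1}}\le\min(1,\lambda_i)$, Hadamard's inequality gives the last of the bounds
\begin{equation}\label{sizes}
X\le G\le N\min(\beta_1,\lambda_l),\quad S^X_{II}\le X\frac{\lambda_{\max I}}{\lambda_l},\quad S^G_{II}\le N\min(1,\lambda_{\max I}).
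\end{equation}
Put $Q_X=\tr(S^XQ)/X$ and $Q_G=\tr(S^GQ)/G$. By \eqref{logf}, $\pm\cD\le N(h\psi)^{-1}\operatorname{diag}(\lambda_i^{-1})$. So for $\sigma_l=\sigma_l(\lambda)$, using the Cauchy--Schwarz inequality,
\begin{equation}\label{dX}
\frac{L\sigma_l}{\sigma_l}=Q_X+O\Big(\frac1{h\psi\lambda_l}\Big),\qquad|\nabla\log\sigma_l|^2\le Q_X.
\end{equation}
Next, $S^G=\mathcal R^*\mathcal R$ with $\mathcal R\vartheta=(\sqrt\psi\,\vartheta,n\wedge\vartheta)$. By \eqref{nder}, the Hilbert--Schmidt norms of $\mathcal R_{(e)}\mathbf H^{1/2}$ and $\mathcal R_{(e)(e)}\mathbf H^{1/2}$ are at most $N\sqrt X\|e\|$ and $N\sqrt X\|e\|^2$. Hence
\begin{equation}\label{dG}
\begin{aligned}
\frac{LG}G&=Q_G+O\Big(\sqrt{X/G}\,\big(\cG+\sqrt{Q_G\cG}\big)+\frac1{h\psi G}\Big),\\
|\nabla\log G|&\le\sqrt{Q_G}+N\sqrt{\cG X/G}.
\end{aligned}
\end{equation}

The deviation from rank $l$ will be measured by
$$\cE=\min\Big(1,\frac{\lambda_{l+1}+\rho}{X^2}\Big)\cG+\sum_{m>l}\min\Big(1,\frac{\lambda_m}{X^2}\Big)(\Gamma_1+\dots+\Gamma_m).$$
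We claim that
\begin{equation}\label{QXG}
Q_X\le NQ_G+N\cE.
\end{equation}
By \eqref{sizes}, $(S^X_{II}/X+S^G_{II}/G)Q_{II}\le N\cE$ for $I\ne I_0$. As $S^X$ is diagonal, it remains to bound $Q_{I_0I_0}$. If $S^G_{I_0I_0}<G/2$, then $\lambda_{l+1}\ge cG$, so $Q_{I_0I_0}\le N\cE$. Otherwise use
$$\tr(SQ)\ge\tfrac12S_{I_0I_0}Q_{I_0I_0}-N\sum_{I\ne I_0}S_{II}Q_{II}$$
with $S=S^G$. This follows from the triangle inequality for the Hilbert--Schmidt norm of $S^{1/2}Q^{1/2}$.

\medskip\noindent\emph{Step 3. With $r=\rho^{1/30}$, the function $X^\gamma\cE\,1_{\{X\ge r\}}$ is negligible.}
Let $\nu=\gamma/7$. Since $X_{l+1}\approx X\lambda_{l+1}$, the first term of $\cE$ contributes at most $N(X_{l+1}+\rho)^\nu\cG$, which is negligible. For the other terms put $t=\rho^{1/4}$ and
$$\Psi=\log\psi+\int_0^1\log\det\Big(I+\frac H{s+t}\Big)d(s^\nu),\qquad Z=\big(X(X_{l+1}+t)e^\Psi\big)^\nu.$$
We have $e^\Psi\approx\psi(1+\lambda_1)$, so $cX\le e^\Psi\le N$. By $(P_{l+1})$, $\sup Z\to0$ and $Z\cG$ is negligible.

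Consider a point where $Z>\rho^{\nu/3}$. There $X\ge c\rho^{1/3}$, so \eqref{amgm} and \eqref{sizes} give $(h\psi)^{-1}\le N\min(t,X)\cG$. Apply \eqref{dX} for $l$ and $l+1$, together with $X_{l+1}\le N\lambda_{l+1}$ and
$$(a+b)L\log(a+b)\ge aL\log a+bL\log b.$$
This shows that $L\log X$ and $L\log(X_{l+1}+t)$ are at least $-N\cG$.

For constant $\tau$ and $a_i=\lambda_i/(\lambda_i+\tau)$,
$$L\log\det(I+H/\tau)=\sum_{i,j,k}a_i(1-a_j)C_{ijk}^2+\sum_ia_i\cD_{ii}.$$
For $\tau=s+t$ the last sum is $O(\cG)$. The dependence of $t$ on $x$ adds
$$O(\cG)-2\sum a_i(1-a_i)C_{iik}(\log\tau)_{(e_k)},$$
which costs at most half of the first sum plus $N\cG$. Put $\bar\lambda_i=\min(1,\lambda_i)$ and $\pi_i=\bar\lambda_i(\bar\lambda_i+t)^{\nu-1}$. Integrating over $s\approx\bar\lambda_i+t$, we find in $L\Psi$ the term $c\pi_iC_{ijk}^2$ whenever $i\le j$ and $j\ge2$. By symmetry this covers every component except $C_{111}=(\log f)_{(e_1)}-\sum_{j\ge2}C_{1jj}$. Moreover $\pi_1(\log f)_{(e_1)}^2\le N/(h\psi t)\le N\cG$. Therefore
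$$LZ\ge cZ\sum\pi_i\Gamma_i-NZ\cG.$$
Considering $(Z-\rho^{\nu/3})_+$, we conclude that $Z\sum\pi_i\Gamma_i\,1_{\{Z>\rho^{\nu/3}\}}$ is negligible.

Where $X\ge r$, we have $Z\ge c(X^2t)^\nu>\rho^{\nu/3}$. There, for $m>l$ and $i\le m$,
$$Z\pi_i\ge cX^{3\nu}\lambda_m(\lambda_m+t)^{2\nu-1}\ge cX^{7\nu}\min(1,\lambda_m/X^2).$$
The last inequality is clear if $\lambda_m\ge t$, and follows from $X^2\ge\sqrt t$ otherwise. This proves the claim.

\medskip\noindent\emph{Step 4. A test function for small $X/G$.}
Fix a smooth nondecreasing $\eta$ with $\eta=2$ on $[0,1]$, $\eta(s)\ge s$, and $\eta(s)=s$ for $s\ge3$. For $\epsilon,\delta\in(0,1)$ put
$$\kappa=r\,\eta(X/r)/G,\qquad F_1=G^\gamma(\kappa^\gamma+\delta)^{-\epsilon},\qquad D'=\{G\ge r^{2/3}\}.$$
We claim that $\epsilon$ and $\kappa_0\in(0,1)$ can be chosen independently of $\delta$ so that
\begin{equation}\label{F1}
LF_1\ge cX^\gamma\cG-NX^\gamma\cE\,1_{\{X\ge r\}}-Nr^\gamma\cG\quad\text{in }D'\cap\{\kappa\le\kappa_0\}.
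\end{equation}
In \eqref{F1} the constants may depend on $\delta$. In the computation below they do not.

In $D'$ we have $X/G\le\kappa\le2$ and $(h\psi G)^{-1}\le Nr\cG$. By \eqref{dG},
$$\frac{LG^\gamma}{\gamma G^\gamma}=\frac{LG}G-(1-\gamma)|\nabla\log G|^2\ge\frac\gamma2Q_G-N(\sqrt\kappa+r)\cG.$$
With $\omega=\kappa^\gamma/(\kappa^\gamma+\delta)$, differentiation gives
$$\frac{LF_1}{F_1}\ge\frac{LG^\gamma}{G^\gamma}-\epsilon\gamma\omega\Big[L\log\kappa+2\gamma|\nabla\log\kappa|^2+\gamma|\nabla\log G|^2\Big].$$
If $X\ge3r$, then $\log\kappa=\log\psi+\log\sigma_l-\log G$, and $L\log\psi+4\gamma|\nabla\log\psi|^2\le-c\cG$. By \eqref{dX}--\eqref{QXG} the bracket is then at most
$$-c\cG+N\big(Q_G+\cE+(\sqrt\kappa+r)\cG\big).$$
If $X<3r$, it is at most $N(\cG+Q_G+\cE1_{\{X\ge r\}})$.

Choose $\epsilon$ so that the terms $Q_G$ are absorbed. For $\kappa\le1$ we have $\kappa^\gamma/2\le\omega\le\kappa^\gamma/\delta$. So for small $\kappa_0$ the gain $c\epsilon\omega\cG$ absorbs $N\sqrt\kappa\,\cG$ in the first case. In the second case $G^\gamma\kappa^\gamma\le Nr^\gamma$. This proves \eqref{F1}.

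\medskip\noindent\emph{Step 5. A test function for $X/G$ bounded below.}
For a decomposable $l$-covector $\vartheta\ne0$ with kernel $E$, let $q=\max_{x+E}\psi$. The bounds on $\psi_{xx}$ give $q\approx\psi+|n_E|^2$, where $n_E$ is the projection of $n$ on $E$. That is,
\begin{equation}\label{cap}
q|\vartheta|^2\approx S^G(\vartheta).
\end{equation}
Let $0\le\zeta\le1$ be smooth, with $\zeta=1$ on $[0,1]$ and $\zeta=0$ on $[2,\infty)$. Define
$$\Omega(x,\vartheta)=qe^{-\psi/q}\,\zeta\Big(\frac q{R\psi}\Big)|\vartheta|^2,\qquad T(x)=\max_\vartheta\frac{\Omega(x,\vartheta)}{|\vartheta|^2_{H^{-1}}}.$$
By \eqref{cap}, $T\le N_1G$ with $N_1$ independent of $R$. We claim that for each $\kappa_1\in(0,1)$ one can choose $R$ so that, wherever $X\ge\max(\kappa_1G,r)$,
\begin{equation}\label{T}
T\ge c_1X,\qquad L\log T\ge c\cG-N\cE,
\end{equation}
with $c_1$ independent of $\kappa_1$ and $R$.

Fix such a point $x_0$. For $\vartheta=e^1\wedge\dots\wedge e^l$ we have $\psi|\vartheta|^2\approx X$, so $q\le N\psi/\kappa_1$ by \eqref{cap}. This gives $T\ge c_1X$ for large $R$.

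Now let $\vartheta=\sum\vartheta_Ie^I$ be a maximizer, with $\sum\vartheta_I^2=1$. Call $x_0$ \emph{flat} if $\lambda_{l+1}\le c_2X^2$, where $c_2$ is small. At a flat point
$$cX\le S^G(\vartheta)\le N(G\vartheta_{I_0}^2+\lambda_{l+1}).$$
Hence $\vartheta_{I_0}^2\ge c\kappa_1$ and $\psi|\vartheta|^2\ge c\kappa_1X$, so $q\le N\psi/\kappa_1^2$. These constants do not depend on $R$. We fix $R$ so that $q<R\psi$ at flat points. From now on constants may depend on $\kappa_1$ and $R$, and $c_2$ may be decreased.

Whether or not $x_0$ is flat, at the maximizer we have $q\le2R\psi$, $\zeta\ge c$, and $\psi|\vartheta|^2\approx|\vartheta|^2_{B^{-1}}\approx X$. Measure $x$ in the norm $\|\cdot\|$ taken at $x_0$. Then $\psi/\psi(x_0)$ has bounded gradient at $x_0$ and bounded Hessian. It is uniformly concave along $E$, because $|n_E|^2\le N\psi$. By the implicit function theorem, $q/\psi(x_0)$ has bounded first and second derivatives in $(x,E)$. Consequently:
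\begin{itemize}
\item[($*$)] at $(x_0,\vartheta)$, the first and second derivatives of $\log\Omega$ are bounded, if increments of $x$ are measured by $\|\cdot\|$ and those of $\vartheta$ by $X^{-1/2}|\cdot|_{B^{-1}}$.
\end{itemize}

Choose an $H$-orthonormal basis $\xi_1,\dots,\xi_d$ with $\xi_m\in E$ for $m>l$. Its dual basis satisfies $|\vartheta^j|_{B^{-1}}\le1$, and we may take $\vartheta=\vartheta^1\wedge\dots\wedge\vartheta^l$. For $i\le l$, vary $\vartheta^i$ in the direction of an arbitrary covector $\theta$. The derivative of $\log|\vartheta|^2_{H^{-1}}$ is $2\theta(\xi_i)$. By maximality and ($*$),
\begin{equation}\label{xi}
|\xi_i|^2\le B(\xi_i)\le N/X,\qquad i\le l.
\end{equation}
So the $e_m$-component of $\xi_i$ has square at most $N\min(1,\lambda_m/X)$. Writing $\tilde C$ for $C$ in the new basis and $\Gamma=\sum_{i\le l}\sum_{j,k}\tilde C_{ijk}^2$, we get, with the help of \eqref{amgm},
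\begin{equation}\label{small}
\min\Big(1,\frac{\lambda_{l+1}}{X^2}\Big)\Gamma+\sum_{i\le l}\Big(|\cD(\xi_i,\xi_i)|+\|\xi_i\|^2\Big)\le N\cE.
\end{equation}

If $x_0$ is not flat, keep $\vartheta$ constant. Then $L\log\Omega\ge-N\cG$ and
$$-L\log|\vartheta|^2_{H^{-1}}=-\sum_{i\le l<m}\sum_k\tilde C_{imk}^2+\sum_{i\le l}\cD(\xi_i,\xi_i).$$
Since $\cG+\Gamma\le N\cE$ in this case, \eqref{T} follows.

If $x_0$ is flat, let $y^k$ be the coordinates of $x-x_0$ in the basis $\xi_k$, and take
$$\vartheta(x)=\bigwedge_{i\le l}\Big(\vartheta^i+\sum_{m>l}\tilde C_{imk}y^k\vartheta^m\Big).$$
Let $V=\operatorname{span}(\xi_1,\dots,\xi_l)$. Expanding $H^{-1}$ shows that the Gram matrix of these factors agrees to second order with $(H|_V)^{-1}$. Hence
$$-L\log|\vartheta(x)|^2_{H^{-1}}=\sum_{i\le l<m}\sum_k\tilde C_{imk}^2+\sum_{i\le l}\cD(\xi_i,\xi_i)\ge-N\cE.$$

It remains to show that $\vartheta(x)$ moves slowly. By \eqref{xi}, $H\ge cXI$ on $V$. If $e\in E$ and $H(e,e)\ge a|e|^2$ with $a\le cX$, then $H\ge(a/2)I$ on $V\oplus\mathbb Re$, so $a\le2\lambda_{l+1}$. Thus $H\le2\lambda_{l+1}I$ on $E$. By \eqref{xi} again, the $E$-component of a $B$-unit vector in the splitting $V\oplus E$ has length at most $NX^{-1/2}$. Therefore
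$$|\vartheta^m|^2_{B^{-1}}\le N\lambda_{l+1}/X,\qquad m>l.$$
By ($*$), the motion of $\vartheta(x)$ changes $L\log\Omega$ by at most
$$N\lambda_{l+1}X^{-2}\Gamma+N\big(\lambda_{l+1}X^{-2}\Gamma\cG\big)^{1/2}\le N\cE+N\sqrt{\cE\cG}.$$
For fixed $\vartheta$, the function $q$ is constant along $E$ and $\zeta=1$ nearby. So $(\log\Omega)_{(\xi_m)(\xi_m)}=-\psi_{(\xi_m)(\xi_m)}/q\ge c\|\xi_m\|^2$ for $m>l$. The directions $\xi_i$, $i\le l$, contribute $O(\cE)$ by ($*$) and \eqref{small}. As $\cG=\sum\|\xi_k\|^2$, we obtain \eqref{T}.

\medskip\noindent\emph{Step 6. Conclusion.}
In $D'$, the inequality $\kappa\ge\kappa_1$ forces $X\ge3r$ and $\kappa=X/G$, for any fixed $\kappa_1$ and large $M$. Using $T\ge c_1X$, choose $K$ independent of $\delta$ so that $KT^\gamma>F_1$ in $D'\cap\{\kappa\ge\kappa_0\}$. Using $T\le N_1G$, choose $\delta$ so small that $\kappa_1:=\delta^{1/\gamma}<\kappa_0$ and $F_1>KT^\gamma$ where $\kappa\le\kappa_1$. Then choose $R$ as in Step 5, and put
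$$F=\max(F_1,KT^\gamma).$$
We have $F\le NG^\gamma$ everywhere and $F\ge cG^\gamma$ in $D'$. In particular $\{F>r^{\gamma/2}\}\subset D'$. At each point of this set, \eqref{F1} or \eqref{T} applies to a branch that equals $F$. Outside it, $X^\gamma\le G^\gamma\le Nr^{\gamma/2}$. By Step 3 there are $w$ with $\sup|w|\to0$ and
$$L\big[(F-r^{\gamma/2})_++w\big]\ge cX^\gamma\cG>0\quad\text{in }D.$$
The function in brackets has no interior maximum. By \eqref{bdry}, $\limsup G\le N/M$ at $\partial D$. Hence $\sup F\to0$, so $\sup G\to0$, and the last display shows that $X^\gamma\cG$ is negligible. This proves $(P_l)$ and the theorem.\qed

\section{Interior $C^{1,1}$ regularity of the degenerate complex Monge-Amp\`ere equation}

\subsection{Statement of the theorem}
Let $0<\alpha<1$ and let $D=\{\psi>0\}\subset\Cd$ be bounded. We assume that $\psi\in C^{2,\alpha}(\Cd)$, $\psi\le1$, $\psi_z\ne0$ on $\partial D$, and $\psi_{z\bar z}<0$ on $\bar D$. Subscripts $j$ and $\bar k$ denote derivatives in $z^j$ and $\bar z^k$.

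\begin{theorem}\label{complex}
Let $g\in C^{1,1}(\bar D)$ and $f\ge0$, and let $u$ be the plurisubharmonic solution of \eqref{CMA}.

{\rm(a)} If $f^{1/p}\in C^{1,1}(\bar D)$ for some $p\ge d-1$, then $u\in C^{0,1}(\bar D)$, $u_{z\bar z}\in L^\infty_{loc}(D)$, and a.e. in $D$
$$0\le u_{j\bar k}\xi^j\bar\xi^k\le N\bigg(|\xi|^2+\frac{|\psi_j\xi^j|^2}\psi\bigg),\quad\forall\xi\in\Cd.$$

{\rm(b)} Assume one of the following:
\begin{itemize}
\item[(i)] $f^{1/p}\in C^{1,1}(\bar D)$ for some $p>d-1$;
\item[(ii)] $f^{1/d}$ is Lipschitz, and $f^{1/d}+K_0|z|^2$ is locally convex in $D$ for some $K_0$;
\item[(iii)] $f^{1/(d-1)}$ extends to a nonnegative $C^{2,\alpha}$ function near $\bar D$.
\end{itemize}
Then $u\in C^{1,1}_{loc}(D)\cap C^{0,1}(\bar D)$, and a.e. in $D$
$$-N\bigg(|\xi|^2+\frac{\psi_{(i\xi)}^2}\psi\bigg)\le\uxx\le N\bigg(\wt\bigg),\quad\forall\xi\in\Cd.$$
The constants depend only on $d,\alpha,\psi$, $|g|_{1,1,D}$ and the quantities in the assumption on $f$.
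\end{theorem}

\begin{remark}
The example of Remark \ref{sharp}, with $\re z^d$ in place of $x^d$, shows that the upper bounds are sharp. The lower bound $\uxx\ge0$ displayed in \cite[Theorem 3.1]{Z1} does not hold in general, as $u=\re\,(z^1)^2$ shows.
\end{remark}

\begin{remark}
Case (ii) is the assumption of \cite{Z1}. Applied to $u(\log|z^1|,\dots,\log|z^d|)$, it also gives the second derivative estimate of \cite{Z1} for the real equation, in $C^{2,\alpha}$ domains.
\end{remark}

\subsection{Proof of Theorem \ref{complex}}
\mbox{}

\medskip\noindent\emph{Step 1. The right-hand side.}
Let $\phi=f^{1/d}$ and $t=|\xi|^2+\psi_{(\xi)}^2/\psi$. Note that $\psi(z+s\xi)\approx\psi(z)$ for $|s|\le c\sqrt{\psi/t}$. We claim that in all cases
\begin{equation}\label{H1}
|\phi_z|\le N\psi^{-1/2},
\end{equation}
and that in case (b) there is $\theta\in[0,1/(d-1))$ such that
\begin{equation}\label{H2}
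\delta_\xi^2\phi\ge-Nt\,(\phi^{-\theta}+\psi^{-1})\quad\text{whenever }t\le c\psi.
\end{equation}
Under (ii) this is clear.

If $k=f^{1/p}\in C^{1,1}(\bar D)$, then \eqref{H1} follows from $|k_z|^2\le Nk/\psi$ and $p/d\ge1/2$. For $p\ge d$, condition (ii) holds. For $d-1<p<d$ take $\theta=d/p-1$, so that $\phi/k=\phi^{-\theta}$. If $t\ge ck$, use $\delta^2_\xi\phi\ge-2\phi$. Otherwise, $k\ge0$ on the segment above gives $k_{(\xi)}^2\le Nt(k+k^2/\psi)$, and Taylor's formula gives $\delta^2_\xi\phi\ge-N\phi(t/k+t/\psi)$.

Under (iii), let $k=f^{1/(d-1)}$, which we may assume small after multiplying by a constant. Then $\sqrt k$ is Lipschitz on $\bar D$, which gives \eqref{H1}. Fix $z$ with $k(z)>0$ and a unit vector $e$, and define $R$ by $R^{2+\alpha}=k(z)$. Let $P(s)$ be the second order Taylor polynomial of $k(z+se)$ plus $N'R^\alpha s^2$. For large $N'$ we have $0\le P(s)-k(z+se)\le NR^\alpha s^2$ on $[-R,R]$, and $P(\pm R)>P(0)$. So $P\ge0$ on $\mathbb R$, and $\sqrt P$ is convex. It follows that
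$$\delta^2_{se}\sqrt k\ge-Ns^2R^{\alpha/2}/\sqrt{k(z)}.$$
Indeed, use $\sqrt P-\sqrt k\le(P-k)/\sqrt P$ for $s^2\le ck(z)$, use $\sqrt P-\sqrt k\le\sqrt{P-k}$ for the other $|s|\le R$, and use $\delta^2_{se}\sqrt k\ge-2\sqrt{k(z)}$ for $|s|>R$. Since $\phi$ is a convex increasing function of $\sqrt k$, we get $\delta^2_{se}\phi\ge-Ns^2\phi R^{\alpha/2}/k$. This implies \eqref{H2}.

\medskip\noindent\emph{Step 2. Reduction.}
We approximate as in Section 2. In case (b) we mollify $\max(\phi,\varepsilon)$ instead of $k$, which preserves \eqref{H1} and \eqref{H2} up to constants. So we may assume that the data and $u$ are smooth on $\bar D$ and that $f>0$. Again $|u-g|\le N\psi$, and \eqref{bdry} holds. Put
$$L=u^{j\bar k}\partial_j\partial_{\bar k},\qquad\cF=\textstyle\sum u^{j\bar j},\qquad\cL=-L\psi\approx\cF,\qquad\cG=\cF/\psi+|\psi_z|_u^2/\psi^2.$$
Here $|\cdot|_u$ is the norm of the inner product $\langle a,b\rangle=u^{j\bar k}a_j\bar b_k$, and $|\nabla v|_u^2=|v_z|_u^2+|\bar v_z|_u^2$. We have $-L\psi^\gamma\ge c\psi^\gamma\cG$ for $0<\gamma<1$. The arithmetic-geometric mean inequality gives
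\begin{equation}\label{camgm}
\frac1\phi\le\cF,\qquad\frac1{\psi\phi}\le N\psi^{1/d}\cG.
\end{equation}
For a unit vector $e$ we get $|Lu_{(e)}|=d\,|\phi_{(e)}|/\phi\le-NL\sqrt\psi$. Hence $|u_z|\le N$ in $D$.

Let $\sigma=\sqrt\psi$, $n=(\psi_z)^\sharp$ and $\Psi=-(\psi_{z\bar z})^\sharp\ge cI$. We have $\cF+|\nabla\sigma|_u^2+\sigma|L\sigma|\le N\psi\cG$. The usual bounds for mollifications of $C^{2,\alpha}$ functions therefore yield
\begin{equation}\label{moll}
\begin{aligned}
|n-\psi_z|+\cG^{-1/2}|\nabla n-\nabla\psi_z|_u+\cG^{-1}|Ln|&\le N\sigma^{1+\alpha},\\
|\Psi+\psi_{z\bar z}|+\cG^{-1/2}|\nabla\Psi|_u+\cG^{-1}|L\Psi|&\le N\sigma^\alpha.
\end{aligned}
\end{equation}
At a point $z_0$ we shall extend a vector $\xi$ to the holomorphic field $\xi(z)=\xi+A(z-z_0)$, for a suitable complex matrix $A$. Functions of $(z,\xi)$ are then differentiated along this field. We shall use the identity
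\begin{equation}\label{quot}
L\frac{|m|^2}\omega=\frac{|\nabla m-b\nabla\omega|_u^2}\omega+2\re(\bar b\,Lm)-|b|^2L\omega,\qquad b=\frac m\omega.
\end{equation}
Below, $\psi_1$ is a small constant such that $|\psi_z|\ge c$ where $\psi\le\psi_1$.

\medskip\noindent\emph{Step 3. Proof of {\rm(a)}.}
Let $m=n_j\xi^j$, $a=m/\psi$, and $B=\Psi_{j\bar k}\xi^j\bar\xi^k+|m|^2/\psi$. This form is comparable to the weight in (a). Where $\psi\le\psi_1$ take
$$A=aI+P,\qquad\psi_jP^j_k=-\psi_{jk}\xi^j,\qquad|P|\le N|\xi|.$$
Write $B_{\bar\xi}$ for the covector $\Psi_{j\bar k}\xi^j+a\bar n_k$. By \eqref{moll}, up to errors $O(\sigma^{1+\alpha}\sqrt{B\cG})$ in $|\cdot|_u$, we have $m_z-a\psi_z=0$ and $m_{\bar z}-a\psi_{\bar z}=-B_{\bar\xi}$. Also
$$Lm=-a\cL+O(\sigma^{1+\alpha}\sqrt B\,\cG),\qquad L(\Psi_{j\bar k}\xi^j\bar\xi^k)=|a|^2\cL+O(\sigma^\alpha B\cG).$$
After applying \eqref{quot}, the terms $|a|^2\cL$ cancel, and
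$$LB\le|B_{\bar\xi}|_u^2/\psi+N\sigma^\alpha B\cG.$$
Where $\psi>\psi_1$ this holds with $A=0$.

Let $\beta$ be the largest eigenvalue of $u_{z\bar z}$ relative to $B$, and $\gamma=\min(\alpha/2,1/d)$. By \eqref{bdry}, $\limsup\beta\le N$ at $\partial D$. Suppose that $\log\beta-K\psi^\gamma$ has an interior maximum, with eigenvector $\xi$. There $|B_{\bar\xi}|_u^2=B/\beta$. For a holomorphic field, Bochner's formula for the K\"ahler metric $u_{z\bar z}$ gives
$$L\log(u_{j\bar k}\xi^j\bar\xi^k)\ge\frac{(\log f)_{j\bar k}\xi^j\bar\xi^k}{u_{j\bar k}\xi^j\bar\xi^k}\ge-\frac N{f^{1/(d-1)}\psi\beta},$$
where we used \eqref{logf}. For large $K$ we conclude that $\psi^\gamma\cG\le N/(f^{1/(d-1)}\psi\beta)$. On the other hand, $\psi\cG\ge c\,(\beta/(\psi f))^{1/(d-1)}$, as in \eqref{amgm}. Thus $\beta\le N$ at the maximum, which proves (a).

\medskip\noindent\emph{Step 4. A barrier for the real Hessian.}
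Put $\delta=1-\theta(d-1)>0$ and $h=\phi^{1+\theta}$, and fix
$$\gamma=\min\{\alpha/4,\ \delta/40,\ 1/(64d)\}.$$
The letters $B$, $m$, $a$ are now redefined.

\begin{lemma}\label{barrier}
There is a real quadratic form $B(z,\xi)\approx|\xi|^2+\psi_{(\xi)}^2/\psi$, smooth in $z\in D$, with $|B_z|\le NB/\psi$ and the following property. For each $(z,\xi)$ there is $A$ with $|A|^2\le NB/\psi$ and
$$LB\le N|B_\xi|_u^2-c\,\big(\psi^\gamma B\cG+|A|^2\cF\big).$$
\end{lemma}

\begin{proof}
For small $\lambda$, let $\zeta(s)=s^\gamma/(1+s^\gamma)$, always evaluated at $s=\psi/\lambda$. Define the following functions of $\psi$:
$$\chi=\lambda+\psi-\tfrac14\psi^{1+\gamma}+\lambda\zeta,\qquad\mu=3\lambda+\psi-\lambda\zeta,\qquad\omega=\int_0^\psi\frac{d\psi}\mu.$$
Put $m=2\re(n_j\xi^j)$ and $B=\chi|\xi|^2+Km^2/\omega$. Until $\lambda$ is fixed, constants are independent of it. We have $\chi\le\mu\approx\chi\approx\lambda+\psi$ and $\omega\approx\log(1+s)\ge c\psi/\mu$. Also $\chi'=\chi_0+\zeta'$ with $1/2\le\chi_0\le1$. Considering $s\le1$ and $s\ge1$ separately, we find
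\begin{equation}\label{chi}
c\mu\psi^{\gamma-1}\le\chi'\le N\mu/\psi,\qquad-\chi''\ge c\mu\psi^{\gamma-2}.
\end{equation}

Where $\psi\le\psi_1$, let $a=m/(\mu\omega)$ and $t'=\mu(|\xi|^2+\psi a^2)$, and take
$$A=aI+P,\qquad\psi_jP^j_k=-(\psi_k)_{(\xi)},\qquad|P|\le N|\xi|.$$
By \eqref{moll},
$$|\nabla m-a\nabla\psi|_u\le N\sigma^{1+\alpha}\sqrt{t'\cG/\mu},\qquad|Lm+2a\cL|\le N\sigma^{1+\alpha}\sqrt{t'/\mu}\,\cG.$$
So, up to errors $O(\sigma^\alpha t'\cG)$, \eqref{quot} and \eqref{chi} give
\begin{align*}
L(m^2/\omega)&\le-3\mu a^2\cL+(1-\zeta')a^2|\psi_z|_u^2,\\
L(\chi|\xi|^2)&\le|\xi|^2\big(\chi''|\psi_z|_u^2-\chi'\cL\big)+2\mu a^2\cF+2(\chi_0+\zeta')\,a\re\langle\psi_z,\bar\xi\rangle.
\end{align*}
In the last term, the part with $\zeta'$ is at most $\frac12\zeta'|\xi|^2\cL+N\zeta'a^2|\psi_z|_u^2$. In the part with $\chi_0$ substitute $\chi\bar\xi=B_\xi-2K\mu an$. Up to $O(K\sigma^\alpha t'\cG)$, this part is at most
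$$-2Ka^2|\psi_z|_u^2+2\lambda^{-1}|a|\,|\psi_z|_u|B_\xi|_u.$$
Fixing $K$ large, we obtain
\begin{multline*}
LB\le N\lambda^{-2}|B_\xi|_u^2+N\sigma^\alpha t'\cG\\
-c\Big[|\xi|^2\big(\chi'\cF-\chi''|\psi_z|_u^2\big)+a^2\big(\mu\cF+\chi'|\psi_z|_u^2\big)\Big].
\end{multline*}
By \eqref{chi} the bracket is at least $c\psi^\gamma t'\cG$. It also dominates $c\lambda|A|^2\cF$. Since $\gamma<\alpha/2$, we can fix $\psi_1$, independently of $\lambda$, so that half of it absorbs the error.

Where $\psi>\psi_1$ take $A=0$. Then $LB\le|\xi|^2(-\cL/2+N\cF/\omega)$. We fix $\lambda$ so small that $\omega(\psi_1)$ is large and this is at most $-c|\xi|^2\cF$. With $\lambda$ fixed, $\mu\approx1$, $\omega\approx\psi$ and $t'\approx B$, and the lemma follows.
\end{proof}

\medskip\noindent\emph{Step 5. The maximum principle for second differences.}
For small $c_0$ let $\mathcal U=\{(z,\xi):0<B(z,\xi)<c_0\psi(z)\}$. On $\mathcal U$ put
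$$t=B(z,\xi),\qquad v=u(z+\xi)-u(z-\xi),\qquad U=\delta^2_\xi u+v^2.$$

\begin{lemma}\label{three}
Let $M$ be large and let $\Xi=\Xi(z)$ be smooth. Suppose that $U-MF(B)+\Xi$ has a local maximum at a point of $\mathcal U$ at which $F''\le0$ and $1/2\le F'\le2$. Then at this point
$$cM\psi^\gamma t\,\cG+L\Xi\le N\min(1,t/h).$$
\end{lemma}

\begin{proof}
Take $A$ from Lemma \ref{barrier}. Let $\phi_\pm=\phi(z\pm\xi)$ and $J_\pm=|\det(I\pm A)|^{2/d}$. The maps $z\pm\xi(z)$ are holomorphic, so the arithmetic-geometric mean inequality gives $L[u(z\pm\xi(z))]\ge d\,J_\pm\phi_\pm/\phi$. Since $|v|\le N|\xi|\le1/4$,
$$LU\ge\frac d\phi\Big[(1+2v)J_+\phi_++(1-2v)J_-\phi_--2\phi\Big]+2|v_z|_u^2.$$
Here $(1\pm2v)J_\pm=1\pm b+O(t/\psi)$ with $|b|\le N\sqrt{t/\psi}$, and $|\phi_\pm-\phi|\le N\sqrt{t/\psi}$ by \eqref{H1}. So the bracket is at least $\delta_\xi^2\phi-Nt/\psi$. By \eqref{H2}, \eqref{camgm} and $\delta^2_\xi\phi\ge-2\phi$,
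$$LU\ge-N\min(1,t/h)-N\psi^\gamma t\,\cG+2|v_z|_u^2.$$
Maximality in $\xi$ gives $u_z(z+\xi)-u_z(z-\xi)=MF'B_\xi+O(|\xi|)$. Hence along the field $v_z=MF'B_\xi+O(|\xi|+|A|)$, and
$$|v_z|_u^2\ge cM^2|B_\xi|_u^2-N(|\xi|^2+|A|^2)\cF.$$
Finally $LF(B)\le F'LB$. The lemma now follows from Lemma \ref{barrier} for large $M$.
\end{proof}

\medskip\noindent\emph{Step 6. Proof of {\rm(b)}.}
Let $F(t)=t-t^{1+\gamma}$, with $c_0$ so small that $F'\ge3/4$ on $(0,c_0)$. Put
$$M=\sup_{\mathcal U}\frac U{F(B)}.$$
Letting $\xi\to0$ gives $\uxx\le MB$. Plurisubharmonicity gives $\uxx\ge-u_{(i\xi)(i\xi)}$. So it suffices to bound $M$. Suppose that $M$ is large, and note that all second derivatives of $u$ are at most $NM/\psi$.

The supremum is attained. Indeed, the quotient is at most $N$ where $B\ge c_0\psi/2$, because $|u-g|\le N\psi$. Its upper limit as $\psi\to0$ is at most $N$, by \eqref{bdry}. For small $\xi$, $U$ is a quadratic form in $\xi$ plus $O(|\xi|^4)$. If this form reached $MB$ at some point, the term $t^{1+\gamma}$ would make the quotient exceed $M$. So a maximizing sequence cannot have $\xi\to0$. Let $(z_0,\xi_0)$ be a maximum point, with values $t_0,\psi_0$. By Lemma \ref{three}, at this point
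\begin{equation}\label{bad}
M\psi^\gamma t\,\cG\le N\min(1,t/h).
\end{equation}
Let $\Lambda$ be the largest eigenvalue of $u_{z\bar z}$. Since $\cF\ge(\Lambda/\phi^d)^{1/(d-1)}$ and $\cG\ge c/(\psi^2\Lambda)$, inequality \eqref{bad} implies
\begin{equation}\label{bad2}
\Lambda\le\psi^{1-\gamma}\phi^\delta,\qquad t\le\psi^{5/2}/M.
\end{equation}

We now move the maximum slightly in order to control $\Delta u$ in a whole ball. Let $r=N_0\sqrt{t_0}$, where $N_0$ is such that $B\le2t_0$ implies $|\xi|\le r/8$. Let $\nu$ be the probability measure on $\{|y|<r\}$ with density proportional to $|y|^{2-2d}$. By \eqref{bad2}, $r\le Nt_0^{1/10}\psi_0$. Put
$$\tau=\psi_0t_0^{2\gamma},\qquad\Xi_1(z)=\tau\int\big(u(z+y)-u(z)\big)\nu(dy),\qquad\ell(s)=s+s^{-1}-2.$$
On the compact subset of $\mathcal U$ where $\psi/\psi_0$ and $B/t_0$ lie in $[1/2,2]$, we have $0\le\Xi_1\le NMt_0^{1+2\gamma}$. So for a suitable $N_1$ the function
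$$U-MF(B)+\Xi_1-N_1Mt_0^{1+2\gamma}\big[\ell(\psi/\psi_0)+\ell(B/t_0)\big]$$
is negative on the boundary of this set and nonnegative at $(z_0,\xi_0)$. It has an interior maximum $(z_1,\xi)$. All quantities are now evaluated there. We have $t\approx t_0$, $\psi\approx\psi_0$, and
\begin{equation}\label{near}
U(z_1,\xi)\ge MF(t)-NMt^{1+2\gamma}.
\end{equation}

Since $t_0\le1/M$, Lemma \ref{three} applies with $F+N_1t_0^{1+2\gamma}\ell(\cdot/t_0)$ in place of $F$. The term with $\ell(\psi/\psi_0)$ contributes $O(Mt^{1+2\gamma}\cG)$, which is absorbed. Let
$$Z(y)=u_{z\bar z}(z_1)^{-1/2}\,u_{z\bar z}(z_1+y)\,u_{z\bar z}(z_1)^{-1/2}.$$
We obtain
\begin{equation}\label{key}
cM\psi^\gamma t\,\cG+\tau\int(\tr Z-d)\,d\nu\le N\min(1,t/h).
\end{equation}
We have $\tr Z\ge d\,\phi(z_1+y)/\phi$, $B(z_1,y)\le Nt/\psi$ and $\tau\le N\psi$. By \eqref{H2}, the second term of \eqref{key} is therefore at least $-N\min(1,t/h)-Nt/(\psi\phi)$. So \eqref{bad} and \eqref{bad2} hold at $(z_1,\xi)$ too. In particular $\psi\ge t^{2/5}$.

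We claim that there is $a_0\in[0,N]$ such that, with $\Delta u$ evaluated at $z_1+y$,
\begin{equation}\label{osc}
\int|\Delta u-a_0|\,d\nu+\Big(\int(a_0-\Delta u)_+^{2d}\,d\nu\Big)^{1/(2d)}\le Nt^{2\gamma}.
\end{equation}
If $\phi\le t^{1/8}$, take $a_0=0$. By \eqref{key} and \eqref{bad2},
$$\int\Delta u\,d\nu\le N\Lambda/\tau\le Nt^{\delta/8-3\gamma}\le Nt^{2\gamma}.$$
If $\phi>t^{1/8}$, take $a_0=\Delta u(z_1)$. Then $t/(h\tau)\le Nt^{1/8}$, and $|\log\det Z|\le Nt^{1/8}$ by \eqref{H1}. So \eqref{key} gives
$$\int(\tr Z-d-\log\det Z)\,d\nu\le Nt^{1/8}.$$
The integrand is at least $c\min(|Z-I|,|Z-I|^2)$, whence $\int|Z-I|\,d\nu\le Nt^{1/16}$. As $\Lambda\le N$ and $\Delta u\ge0$, \eqref{osc} follows.

Finally we double $\xi$. Keep $\xi$ fixed, let $w=\delta_\xi^2u$, and let a bar denote the mean over balls of radius $r/2$. Then
$$\bar u(z)-u(z)=\int_{|y|<r/2}\mathcal K(y)\,\Delta u(z+y)\,dy,\qquad0\le\mathcal K\le N|y|^{2-2d}.$$
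Use the first term of \eqref{osc} at $z_1$. At $z_1\pm\xi$ use the second term and H\"older's inequality. The contributions of $a_0$ cancel, and we get
$$\bar w(z_1)\ge w(z_1)-Nt^{1+2\gamma}.$$
On the ball $|z-z_1|\le r$, both $MB(z,\xi)$ and $v^2$ vary by $O(Mtr/\psi)=O(Mt^{1+2\gamma})$. So \eqref{near} and the definition of $M$ give $w\le w(z_1)+NMt^{1+2\gamma}$ on this ball. These two inequalities show that the mean of $|w-w(z_1)|$ over $|z-z_1|\le r/2$ is at most $NMt^{1+2\gamma}$. Now
\begin{align*}
\delta^2_{2\xi}u(z)&=w(z+\xi)+2w(z)+w(z-\xi),\\
u(z+2\xi)-u(z-2\xi)&=v(z+\xi)+v(z-\xi).
\end{align*}
Averaging over $|z-z_1|\le r/4$, we find a point $z'$ with
$$U(z',2\xi)\ge4U(z_1,\xi)-NMt^{1+2\gamma}\ge4MF(t)-NMt^{1+2\gamma}.$$
But $(z',2\xi)\in\mathcal U$, so $U(z',2\xi)\le MF(4t)+NMt^{1+2\gamma}$. Therefore
$$(4^{1+\gamma}-4)\,t^{1+\gamma}=4F(t)-F(4t)\le Nt^{1+2\gamma}.$$
Thus $t\ge c$. Since $t\le1/M$ by \eqref{bad2}, $M$ is bounded, and (b) is proved.\qed

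\end{document}
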